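# The sharp modulus of continuity of Lyapunov exponents of random matrix products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider i.i.d. or Markov products of finitely many invertible matrices, in any dimension, with no irreducibility, semisimplicity or gap assumption on the matrices. We prove that changing the matrices and the probabilities by $\delta$ changes the top Lyapunov exponent by at most
$$C\,\delta^{\,c(\lambda_1-\lambda_2)}/\log(1/\delta).$$
The constants are uniform on compact parameter sets, and the bound is optimal up to their values. We also prove uniform sub-Gaussian concentration for the logarithm of the norm. Combined with a theorem of Barrientos, our estimates give the optimal pointwise modulus $1/\log(1/\delta)$ for all exponents at every compactly supported law.

## 1. Introduction

### Setting

A *system* of dimension $d$ consists of a finite set $S$ of states and, for each $u\in S$, a probability space $(E_u,p_u)$ of edges leaving $u$. An edge $e$ has an origin $e^-$, a target $e^+\in S$ and a matrix $A_e\in GL_d(\mathbb C)$, all measurable in $e$. We assume that $\|A_e^{\pm1}\|$ is bounded and that the induced chain on $S$ is irreducible, with stationary law $\pi$.

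Starting from $\xi_0$, draw $e_n$ from $p_{\xi_{n-1}}$ and set
$$\xi_n=e_n^+,\qquad G_{ij}=A_{e_j}\cdots A_{e_{i+1}},\qquad G_n=G_{0n}.$$
The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ are defined by
$$\Lambda_j:=\lambda_1+\dots+\lambda_j=\lim_n\tfrac1n\,\mathbb E_\pi\log\|\wedge^jG_n\|.$$
Systems with one state are i.i.d. products.

For an integer $M\ge2$, let $\mathcal C(d,M)$ be the class of systems with at most $M$ states, finitely many edges, all edge weights at least $1/M$, and $\|A_e^{\pm1}\|\le M$.

### Previous results

For compactly supported i.i.d. laws, continuity of the exponents was proved by Bocker-Neto and Viana [BV] for $d=2$, and by Avila, Eskin and Viana [AEV] for all $d$. Malheiro and Viana [MV] treated Markov products with $d=2$. The best quantitative results are of two kinds.

*Bounds between any two nearby laws.* Le Page [LP] proved local Hölder continuity under strong irreducibility and proximality. Later extensions, surveyed in [B], still need $\lambda_1>\lambda_2$ and a weak form of irreducibility. Without irreducibility, Duarte and Klein [DK] obtained the weak-Hölder modulus $\exp(-c\log^\theta(1/\delta))$, $\theta<1$, for finitely supported laws with $d=2$ and $\lambda_1>\lambda_2$.

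*Pointwise bounds, in which one law is fixed.*

- For $d=2$, Tall and Viana [TV] proved log-Hölder continuity everywhere and Hölder continuity when $\lambda_1>\lambda_2$. Tall [T] treats Markov products with $d=2$ and zero gap.
- For general $d$, Liu and Viana [LV] proved log-Hölder continuity at semisimple laws with $\lambda_1=\lambda_d$.
- For general $d$, Barrientos [B] proved Hölder continuity at laws with $\lambda_1>\lambda_2$; see also [BSTV].

To my knowledge, three problems remained open:

1. Find a modulus of continuity valid at every point when $d\ge3$, even for finitely supported laws.
2. Determine the optimal modulus.
3. Decide whether a gap alone gives local Hölder continuity for finitely supported laws. This was open even for $d=2$.

### Results

**Theorem A.** There are $C,c>0$, depending only on $d$ and $M$, with the following property. Let $A,B\in\mathcal C(d,M)$ have the same graph, and suppose that their matrices and weights differ by at most $\delta\le1/2$. Then, for $1\le j<d$,
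$$|\Lambda_j(A)-\Lambda_j(B)|\le C\,\frac{\delta^{\,c(\lambda_j(A)-\lambda_{j+1}(A))}}{\log(1/\delta)}.$$

Since $\Lambda_d=\mathbb E_\pi\log|\det G_1|$ is Lipschitz, every exponent has the uniform modulus $C/\log(1/\delta)$. Moreover, $\lambda_1$ is uniformly $c\gamma$-Hölder on $\{\lambda_1-\lambda_2\ge\gamma\}$. Both conclusions are sharp (Section 8). For Markov products with $d\ge3$, I know of no earlier proof even of continuity in this generality. Kifer's example [K] shows that the lower bound on the weights is needed.

**Theorem B.** There are $C,c>0$, depending only on $d$ and $M$, such that every system in $\mathcal C(d,M)$ satisfies, for all states $u$, all $n\ge1$ and all $t\ge0$,
$$\mathbb P_u\Big(\max_{0\le i\le j\le n}\big|\log\|G_{ij}\|-(j-i)\lambda_1\big|\ge t\Big)\le Ce^{-ct^2/n}.$$

For a fixed i.i.d. law with $\lambda_1>\lambda_2$, a bound of this type with law-dependent constants is due to Barrientos and Malicet [BM].

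For the last result, give $GL_d(\mathbb R)$ the metric $\|g-h\|+\|g^{-1}-h^{-1}\|$. Let $\Delta(\mu,\nu)$ be the 1-Wasserstein distance plus the Hausdorff distance between the supports.

**Theorem C.** Let $\mu$ be any compactly supported law on $GL_d(\mathbb R)$. For all compactly supported $\nu$ with $\delta=\Delta(\mu,\nu)$ small enough, and all $j$,
$$|\lambda_j(\nu)-\lambda_j(\mu)|\le C_\mu/\log(1/\delta).$$

One half of Theorem C uses the main theorem of the preprint [B]. Theorems A and B use no earlier continuity result.

### Method

One step (Proposition 9) adapts the principle of Del Moral and Gerber [DG], which has roots in [HMS]. Multiplying a transport cost by a power of a Lyapunov function $V$ can turn local information into a strict Kantorovich contraction. The new cost need not be a metric. In [DG] the contraction rate depends only on a few numerical constants, and not on the size of $V$.

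Our contraction shares this last feature; its uniformity near reducible systems comes from Propositions 6 and 8. For a fixed law, [BM] contract a cost weighted by the distance to an invariant subspace, but that subspace disappears under perturbation. We construct a separate $V$ for each system. It may be arbitrarily large, but its integral and the contraction rate are uniformly controlled (Propositions 8 and 9). As in [DG], the contraction is checked on Dirac masses by Hölder's inequality.

The construction of $V$ needs an a priori fluctuation bound (Proposition 6), proved by induction on $d$. That proof compares a system with a nearby reducible one, an idea used for $d=2$ in [DK].

## 2. Three elementary lemmas

Write $\lambda=\lambda_1$, $Y_{ij}=\log\|G_{ij}\|$ and $Y_n=Y_{0n}$. For $x\ne0$ and $a\in\mathbb R$, put
$$\sigma_n(x)=\log\frac{|G_nx|}{|x|},\qquad Z_n(x)=Y_n-\sigma_n(x)\ge0,$$
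$$U_n(a)=\max_{0\le i\le j\le n}\big(Y_{ij}-(j-i)a\big),\qquad X_n(a)=\max_{0\le i\le j\le n}\big|Y_{ij}-(j-i)a\big|.$$
Let $\|F\|_q=\max_u(\mathbb E_u|F|^q)^{1/q}$. Throughout, $M$ bounds $\|A_e^{\pm1}\|$, and $|a|\le\log M$. The constants $C,c$ may change from line to line.

Subadditivity and the Markov property give
$$\sum_u\pi(u)\inf_x\mathbb E_u\sigma_n(x)\le n\lambda\le\mathbb E_\pi Y_n.\tag{1}$$
Since $Y_n\le Y_{0i}+Y_{ij}+Y_{jn}$, we also have
$$X_n(a)\le2U_n(a)+(na-Y_n)_+.\tag{2}$$

**Lemma 1.** If $q\ge4$ and $\|Y_n-na\|_q\le K\sqrt n$ for all $n$, then $\|X_n(a)\|_q\le CK\sqrt n$ with $C$ absolute.

*Proof.* Every integer interval splits into dyadic intervals, at most two of each length. Hence
$$\|U_n(a)\|_q\le2\sum_{2^k\le n}(n/2^k)^{1/q}K2^{k/2}\le CK\sqrt n.$$
Now use (2). ∎

**Lemma 2 (perturbation).** Let $r\ge r_0(M)$ and $n\le r^3$. Suppose a sequence of $n$ matrices has $X_n(a)\le r/4$. Change each matrix by at most $e^{-r}$ in norm, and mark the new quantities with primes. Then
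$$\|G'_{ij}-G_{ij}\|\le e^{-r/8}\|G_{ij}\|\qquad(0\le i\le j\le n).$$
In particular $|Y'_{ij}-Y_{ij}|\le1$.

*Proof.* Put $\ell=j-i$ and expand the perturbed product. A term with $k$ perturbations contains $k+1$ unperturbed blocks, of total length $\ell-k$. So the difference has norm at most
$$e^{\ell a+r/4}\big((1+Me^{-3r/4})^\ell-1\big)\le2nMe^{\ell a-r/2}.$$
On the other hand, $\|G_{ij}\|\ge e^{\ell a-r/4}$. ∎

**Lemma 3 (restart).** Let $R\ge1$, $N\ge1$ and $\alpha>0$. The constants below depend only on $M$ and $\alpha$.

(i) If $\mathbb P_u(U_N(a)\le R)\ge\alpha$ for all $u$, then $\mathbb E_ue^{cU_N(a)/R}\le C$ and $\lambda\le a+CR/N$.

(ii) Suppose that $\mathbb P_u\big(U_N(a)\le R,\ \sigma_N(x)\ge Na-R\big)\ge\alpha$ for all $u,x$. Then $|\lambda-a|\le CR/N$, and for all $u,x$,
$$\mathbb E_u\exp\Big(\frac cR\Big[X_N(a)+\max_{n\le N}|\sigma_n(x)-na|\Big]\Big)\le C.$$

*Proof.* We prove (ii). Since $\sigma_N(x)\le\sigma_n(x)+Y_{nN}$, on the given event we have $\sigma_n(x)\ge na-2R$ for every $n\le N$.

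Stop at the first $n$ for which $U_n(a)>R$ or $\sigma_n(x)<na-2R$. Restart from the current state and vector, and repeat. By the strong Markov property, the number $J$ of stops up to time $N$ satisfies $\mathbb P_u(J\ge k)\le(1-\alpha)^k$.

The stops divide $[0,N]$ into at most $J+1$ closed intervals. Put $b=2\log M$, which bounds the overshoot at a stop. For $i\le j$ in one such interval,
$$-3R-2b\le\sigma_j(x)-\sigma_i(x)-(j-i)a\le Y_{ij}-(j-i)a\le R+b.$$
By additivity of $\sigma$ and subadditivity of $Y$, the same holds for all $i\le j\le N$ with the outer bounds multiplied by $J+1$. This gives the exponential moment, and (1) gives the bound on $\lambda$.

For (i), stop only when $U_n(a)>R$ and use only the upper bound. ∎

## 3. Escape from hyperplanes

Call a system *lazy* if each state has a distinguished loop with weight $1/2$ and matrix $I$. Let $\mathbf p(de)=\pi(e^-)p_{e^-}(de)$ be the stationary law of an edge.

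A *trap* for a set $E'$ of edges is a nonempty finite set $F$ of pairs $(v,W)$, with $v\in S$ and $W$ a nonzero proper subspace of $\mathbb C^d$, such that
$$e\in E',\ (e^+,W)\in F\quad\Longrightarrow\quad(e^-,A_e^{-1}W)\in F.$$
A system is *$(D,\zeta)$-free* if no measurable $E'$ with $\mathbf p(E')>1-\zeta$ has a trap of size at most $D$.

The next lemma is a quantitative form of Furstenberg's argument [F] that strong irreducibility prevents concentration on subspaces.

**Lemma 4.** Given $d$, $b\ge1$ and $\theta>0$, there is $D$ such that for every $\zeta>0$ there is $m\ge1$ with the following property. Every lazy $(D,\zeta)$-free system of dimension $d$ with $\min\pi\ge1/b$ satisfies
$$\mathbb P_u(\xi_m=v,\ G_mx\in W)\le\theta\,\pi(v)$$
for all $u,v$, all $x\ne0$ and all hyperplanes $W$.

*Proof.* We prove the statement for subspaces of dimension $j$, by induction on $j\le d-1$. The case $j=0$ is trivial.

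Fix $u,x$ and put $f_n(v,W)=\mathbb P_u(\xi_n=v,\ G_nx\in W)/\pi(v)$ for $\dim W=j$. Then $f_{n+1}=Tf_n$, where
$$Tf(v,W)=\int f(e^-,A_e^{-1}W)\,\mathbf p(de\mid e^+=v).$$
On nonnegative functions, $T$ increases neither the supremum nor the sum $|f|_1:=\sum_{v,W}\pi(v)f(v,W)$.

Let $t=\theta/2$ and $k=\lceil2b/t\rceil$. Apply the induction hypothesis with threshold $t/(2k)$. It gives a size $D'$, and then a time $n$. We will take $D\ge D'$.

For each $v$, fewer than $k$ subspaces satisfy $f_n(v,W)>t$. Indeed, distinct $j$-dimensional subspaces meet inside a $(j-1)$-dimensional one. So $k$ such subspaces would have a union of normalized mass at least $kt-\binom k2\frac t{2k}>b$, whereas the total normalized mass is at most $b$. Thus $h_0=(f_n-t)_+$ satisfies $|h_0|_1\le kb$ and $|h_0^2|_1\le kb^2$.

Put $h_i=T^ih_0$. These functions are summable, hence countably supported. Define
$$\mathcal E_i(e)=\sum_{W:\,h_i(e^+,W)>0}\big(h_i(e^-,A_e^{-1}W)-h_i(e^+,W)\big)^2.$$
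A random variable $\Xi$ that equals $y$ with probability at least $1/2$ has variance at least $\frac14\mathbb E(\Xi-y)^2$. By laziness, this applies to the variance $T(h_i^2)-(Th_i)^2$ at each $(v,W)$, with $y=h_i(v,W)$. Summing gives
$$\tfrac14\int\mathcal E_i\,d\mathbf p\le|h_i^2|_1-|h_{i+1}^2|_1.$$
Given $\ell$, some $i<\ell$ therefore has $\int\mathcal E_i\,d\mathbf p\le4kb^2/\ell$. For $\ell$ large in terms of $k,b,\zeta$, the set $E'=\{\mathcal E_i\le\ell^{-1/2}\}$ has measure greater than $1-\zeta$.

Start at a point where $h_i$ attains its maximum $H$, and use the moves $(e^+,W)\mapsto(e^-,A_e^{-1}W)$ with $e\in E'$. More than $D$ points can be reached within $D$ moves, since otherwise the reachable set would be a trap of size at most $D$. If $H>D\ell^{-1/4}$, then $h_i\ge H-D\ell^{-1/4}$ at all these points. Since $|h_i|_1\le kb$, in either case
$$H\le D\ell^{-1/4}+kb^2/D.$$
Choose $D\ge\max(D',4kb^2/\theta)$, which does not depend on $\zeta$. Then choose $\ell$ large enough that also $D\ell^{-1/4}\le\theta/4$. We get $f_{n+\ell}\le t+h_\ell\le t+H\le\theta$. ∎

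## 4. Fluctuations of order $\sqrt n$

For a lazy system, the chain on $S$ converges to $\pi$ geometrically. For lazy systems in $\mathcal C(d,M)$ this is uniform, because all $M$-step transition probabilities are at least $M^{-M}$. In particular $\min\pi\ge M^{-M}$.

**Lemma 5.** Let the system be lazy, and let $q\ge4$, $N\ge2$ and $0\le R\le K\sqrt N$. Suppose that

(a) $\mathbb P_u(Z_n(x)>R)\le2^{-q}$ for all $n,u,x$;

(b) $\|Z_n(x)\|_q\le K\sqrt N$ and $\|Y_n-n\lambda\|_q\le K\sqrt n$ for all $n\le N$ and all $x$.

Then $\|Y_n-n\lambda\|_q\le CK\sqrt n$ for all $n$. The constant $C$ depends only on $q$ and the chain on $S$, and only on $q,M$ for systems in $\mathcal C(d,M)$.

*Proof.* Put $z_n=\sup_{k\le n,\,x}\|Z_k(x)\|_q$. For $k\le2n$, split the product into two blocks of length at most $n$. Then $Z_k(x)\le Z+Z'$, where $Z$ and $Z'$ are the corresponding quantities for the two blocks and their incoming vectors. Pointwise,
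$$(Z+Z')^q\le(Z+R)^q+(Z'+R)^q+2^{q-1}\big(Z^q1_{Z'>R}+Z'^q1_{Z>R}\big).$$
Conditioning on the first block and using (a), we get $z_{2n}^q\le3(z_n+R)^q$. Therefore
$$z_{2^kN}\le CK\beta^k\sqrt N,\qquad\beta=3^{1/4}<\sqrt2.\tag{3}$$

Next, let $F_1,\dots,F_k$ be functions of the edges in consecutive nonempty time blocks. Suppose each has $L^q$ norm at most $\tau$, conditionally on any starting state of its block. Then
$$\Big\|\sum_i(F_i-\mathbb E_\pi F_i)\Big\|_{L^q(\mathbb P_\pi)}\le C\tau\sqrt k.\tag{4}$$
Indeed, by geometric convergence to $\pi$, the conditional expectation of $\sum_{j>i}(F_j-\mathbb E_\pi F_j)$ given the first $i$ blocks is bounded by $C\tau$. So the Doob martingale of the sum has increments of $L^q$ norm at most $C\tau$, and (4) follows from Burkholder's inequality.

Now let $n>N$, and let $\ell$ be least with $n\le2^\ell N$. For $0\le h\le\ell$, divide $[0,n]$ at the points $\lfloor in/2^h\rfloor$. The resulting level-$h$ intervals have length between $1$ and $2^{\ell-h}N$.

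For an interval $I$ with successive children $I',I''$, put $D_I=Y_{I'}+Y_{I''}-Y_I\ge0$. Choose a unit vector $y$ with $|G_{I'}y|=\|G_{I'}\|$. Then $D_I$ is at most the quantity $Z$ for the block $I''$ and the vector $G_{I'}y$. Hence $\|D_I\|_q\le z_{|I|}$. By telescoping,
$$Y_n-n\lambda=\sum_{I\text{ of level }\ell}(Y_I-|I|\lambda)-\sum_{h<\ell}\ \sum_{I\text{ of level }h}D_I.$$
Apply (4) to each level, and use (b) and (3):
$$\|Y_n-\mathbb E_\pi Y_n\|_{L^q(\mathbb P_\pi)}\le CK\sqrt N\sum_{h\le\ell}2^{h/2}\beta^{\ell-h}\le CK\sqrt n.$$
By (1) and (3), $0\le\mathbb E_\pi Y_n-n\lambda\le z_n\le CK\sqrt n$. Finally, $\mathbb P_u\le\mathbb P_\pi/\pi(u)$. ∎

**Proposition 6.** For every system and every $q\ge4$, there is $C$ such that $\|X_n(\lambda)\|_q\le C\sqrt n$ for all $n$. On $\mathcal C(d,M)$, the constant depends only on $d,M,q$.

*Proof.* We use induction on $d$, for all $M$ and $q$ at once. By Lemma 1, it suffices to bound $\|Y_n-n\lambda\|_q$.

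We may assume that the system is lazy. To see this, halve all weights and add identity loops, which at most doubles $M$. The new product of length $2n$ is $G_J$, where $J$ is an independent Binomial$(2n,1/2)$ variable, and $|Y_J-Y_n|\le|J-n|\log M$. So the new exponent is $\lambda/2$, and the bound for the new system implies the bound for the old one.

If $d=1$, then $Z_n=0$ and Lemma 5 applies with $N=2$. Let $d\ge2$ and put $\theta=2^{-q-1}$.

**Step 1: systems with a trap.** Suppose $F$ is a trap for a set of edges of full measure. We may assume that its subspaces all have the same dimension. Write $F_v=\{W:(v,W)\in F\}$.

We have $A_e^{-1}F_{e^+}\subset F_{e^-}$ for almost every $e$. Since the chain on $S$ is irreducible, all $F_v$ have the same size, and so $A_eF_{e^-}=F_{e^+}$. The chain therefore lifts to $F$. Restrict it to a closed communicating class, which projects onto $S$.

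At each state $(v,W)$, choose an orthonormal basis that begins with a basis of $W$. The matrices become block triangular, and norms of products are unchanged. The diagonal blocks form two systems of smaller dimension, with at most $|F|$ states and the same weights and norm bounds.

Let $\lambda',\lambda''$ be their top exponents, let $X',X''$ be their fluctuations up to time $n$ around these exponents, and let $a=\max(\lambda',\lambda'')$. The off-diagonal block of $G_n$ is a sum of $n$ products, each of norm at most $M^2e^{na+X'+X''}$. Also $\|G_n\|$ dominates the norms of its diagonal blocks. Hence
$$|Y_n-na|\le X'+X''+\log(2+nM^2).$$
By induction, $\lambda=a$ and the proposition holds for this system, for every $q$. On $\mathcal C(d,M)$ the constant depends only on $d,M,q,|F|$.

**Step 2: a sufficient condition for (a).** Suppose that, for all $u,v$ and all unit vectors $x,w$,
$$\mathbb P_u\big(\xi_m=v,\ |\langle w,G_mx\rangle|<\varepsilon\big)\le2^{-q}\pi(v).\tag{5}$$
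Then condition (a) of Lemma 5 holds with
$$R=1+2m\log M+\log_+(1/\varepsilon).\tag{6}$$
This is clear for $n\le m$. For $n>m$, let $w$ be a top right singular vector of $G_{mn}$, so that $|G_nx|\ge\|G_{mn}\|\,|\langle w,G_mx\rangle|$. Given $\xi_m$, the vector $w$ is independent of the first $m$ edges. Now sum (5) over $v$.

**Step 3: a fixed system.** Take $D$ from Lemma 4.

Suppose first that the system is $(D,\zeta)$-free for some $\zeta>0$, and take the corresponding $m$. Then (5) holds for some $\varepsilon>0$, since otherwise a limit of violating pairs $(x,w)$ as $\varepsilon\to0$ would contradict Lemma 4. So Lemma 5 applies with $N=2$.

Otherwise there are edge sets $E_k$ with $\mathbf p(E_k)>1-2^{-k}$ and traps $F_k$ of size at most $D$. By compactness of Grassmannians, a subsequence of $(F_k)$ has a Hausdorff limit $F$. Almost every edge lies in all but finitely many $E_k$. So $F$ is a trap for a set of full measure, and Step 1 applies.

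**Step 4: uniformity on $\mathcal C(d,M)$.** There are finitely many graphs with distinguished loops, so fix one. Call weights *admissible* if they are at least $1/M$ and equal $1/2$ on these loops.

Take $D,m$ from Lemma 4 with $b=M^M$ and $\zeta=M^{-M-1}$. For this $\zeta$, being $(D,\zeta)$-free means that the full edge set has no trap of size at most $D$. That property does not involve the weights.

Let $\mathcal K$ be the compact semialgebraic set of tuples $(A_e)$ with $\|A_e^{\pm1}\|\le M$ and $A_e=I$ on the distinguished loops. Let $\mathcal W$ be the finite, nonempty collection of all sets $\Gamma$ of paths of length $m$ such that:

- the paths in $\Gamma$ have a common origin $u$ and a common end $v$;
- $\mathbb P_u(\Gamma)>\theta\pi(v)$ for some admissible weights.

Writing $A_\omega$ for the product along a path $\omega$, define
$$\varphi(A)=\min_{\Gamma\in\mathcal W}\ \min_{|x|=|w|=1}\ \max_{\omega\in\Gamma}|\langle w,A_\omega x\rangle|.$$
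This function is continuous and semialgebraic. By its definition, (5) holds with $\varepsilon=\varphi(A)$ for all admissible weights.

The zero set $\mathcal Z$ of $\varphi$ is nonempty, since it contains the identity tuple. By Lemma 4, every tuple in $\mathcal Z$ has a trap of size at most $D$. So Step 1 applies uniformly on $\mathcal Z$.

Łojasiewicz's inequality [BCR, Cor. 2.6.7] states the following. If $f,g$ are continuous semialgebraic functions on a compact semialgebraic set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|^L\le C|f|$ for some $L,C$. Hence
$$\operatorname{dist}(A,\mathcal Z)^L\le C\varphi(A)\qquad\text{on }\mathcal K,$$
where tuples are compared by $\max_e\|A_e-B_e\|$.

Let $A\notin\mathcal Z$, and write $\operatorname{dist}(A,\mathcal Z)=e^{-r}$. By (6), condition (a) holds with $R\le C\max(r,1)$. If $r$ is below any fixed constant, Lemma 5 with $N=2$ finishes the proof. So assume that $r$ is large.

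Let $B\in\mathcal Z$ be a nearest tuple, give it the weights of $A$, and put $a=\lambda(B)$. By Step 1,
$$\|X^B_n(a)\|_{2q}\le C\sqrt n.$$
Take $N=\lfloor cr^2\rfloor$, with $c$ so small that $\mathbb P_u(X_N^B(a)>r/4)\le1/4$. By Lemma 2 and (a), for all $u,x$ the event
$$X_N^A(a)\le r/4+1,\qquad Z_N^A(x)\le R$$
has probability at least $1/2$. Apply Lemma 3(ii) with radius $R+r/4+1\le Cr$. It gives
$$\|X_N^A(a)\|_{2q}\le Cr,\qquad\max_{n\le N}\|Z_n^A(x)\|_q\le Cr,\qquad|\lambda(A)-a|\le C/r.$$
For $1\le n\le N$, split according to whether $X_n^B(a)\le r/4$. Lemma 2 and the Hölder and Markov inequalities give
$$\|Y_n^A-na\|_q\le\|X_n^B(a)\|_q+1+\|X_N^A(a)\|_{2q}\,\frac{4\|X_n^B(a)\|_{2q}}r\le C\sqrt n.$$
Also $n|\lambda(A)-a|\le Cn/r\le C\sqrt n$. Since $r\le C\sqrt N$, all hypotheses of Lemma 5 hold with $K$ depending only on $d,M,q$. ∎

## 5. A Lyapunov function for every system

In Sections 5 and 6, systems belong to $\mathcal C(d,M)$. All constants, including those implicit in $\asymp$, depend only on $d$ and $M$.

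**Lemma 7.** For all $s\ge0$, we have $\mathbb E_ue^{sU_n(\lambda)}\le Ce^{Cs^2n}$.

*Proof.* Proposition 6 and Lemma 3(i) give $\mathbb E_u\exp(c_1U_k(\lambda)/\sqrt k)\le C$ for all $k\ge1$. If $0<s\le c_1$, cut time into blocks of length $k=\lfloor(c_1/s)^2\rfloor$. Since $U$ is subadditive over blocks, the Markov property bounds the expectation by $C^{1+n/k}$. If $s>c_1$, use $U_n(\lambda)\le2n\log M$. ∎

The analogous bound for negative moments of $|G_nx|$ is false, because $x$ may lie in or near a slowly growing invariant subspace. It becomes true after a change of norm.

**Proposition 8.** There is $s_0>0$ with the following property. For every system and every $s\in(0,s_0]$, there are seminorms $|\cdot|_u$ and unit vectors $w_u$, for $u\in S$, such that
$$|\langle w_u,x\rangle|\le|x|_u\le|x|,\tag{7}$$
$$\mathbb E_u|G_nx|_{\xi_n}^{-s}\le Ce^{-sn\lambda+Cs^2n}\,|x|_u^{-s}\qquad\text{whenever }|x|_u>0.\tag{8}$$

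*Proof.* Fix $t\in(0,1]$. At the end we take $s=s_0t$. No constant below depends on $t$.

**Step 1: an eigenfunction.** Such eigenfunctions are classical under irreducibility assumptions [GL]. We construct one directly.

The sequence $a_n=\max_u\mathbb E_u\|G_n\|^t$ is submultiplicative. So $\rho=\lim a_n^{1/n}$ exists, $a_n\ge\rho^n$, and $e^{t\lambda}\le\rho\le M$. For $z>\rho$, put
$$h_z(u,x)=\sum_{n\ge0}z^{-n}\mathbb E_u|G_nx|^t.$$
This function is subadditive and absolutely $t$-homogeneous in $x$, and it satisfies $\mathbb E_uh_z(\xi_1,G_1x)=z(h_z(u,x)-|x|^t)$.

Its maximum $H_z$ over states and unit vectors is at least $(dM)^{-1}\sum_nz^{-n}a_n$, which tends to infinity as $z\downarrow\rho$. By subadditivity, the functions $h_z/H_z$ are equicontinuous. A subsequential limit $h\ge0$ is subadditive and $t$-homogeneous, has maximum $1$ over states and unit vectors, and satisfies
$$\mathbb E_uh(\xi_1,G_1x)=\rho\,h(u,x).\tag{9}$$
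Since the weights are at least $1/M$, it follows that
$$h(e^+,A_ex)\le M^2h(e^-,x).\tag{10}$$

**Step 2: adapted coordinates.** For each $u$, choose an orthonormal basis $b_1(u),\dots,b_d(u)$ by letting $b_i(u)$ minimize $h(u,\cdot)$ among unit vectors orthogonal to its predecessors. The numbers $\eta_i(u)=h(u,b_i(u))$ are nondecreasing in $i$. For $x=\sum x_ib_i(u)$,
$$2^{-d}\max_i\eta_i(u)|x_i|^t\le h(u,x)\le d\max_i\eta_i(u)|x_i|^t.$$
The upper bound is subadditivity. For the lower bound, let $x^{(i)}=\sum_{j\ge i}x_jb_j(u)$. Minimality gives $h(u,x^{(i)})\ge\eta_i(u)|x_i|^t$, and subadditivity then gives $h(u,x^{(i+1)})\le2h(u,x^{(i)})$.

For an edge $e$, the image under $A_e$ of $\operatorname{span}(b_1,\dots,b_i)(e^-)$ meets $\operatorname{span}(b_i,\dots,b_d)(e^+)$ nontrivially. So (10) gives $\eta_i(e^+)\le dM^3\eta_i(e^-)$. Since the graph is strongly connected, $\eta_i(u)\asymp\eta_i(v)$ for all $u,v$. The normalization of $h$ gives $\eta_d(u)\asymp1$.

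Fix a state $u_0$ and put $\omega_i=(\eta_i(u_0)/\eta_d(u_0))^{1/t}$. Then $0\le\omega_1\le\dots\le\omega_d=1$ and
$$h(u,x)\asymp\big(\max_i\omega_i|x_i|\big)^t.$$
Let $(a_{ij})$ be the matrix of $A_e$ in the bases at $e^-$ and $e^+$. By (10),
$$|a_{ij}|\le M,\qquad\omega_i|a_{ij}|\le Q\,\omega_j,\qquad\text{where }Q=C^{1/t}\ge1.\tag{11}$$

**Step 3: a change of norm that keeps the matrices bounded.** Let $I=\{i:\omega_i>0\}$. By (11), $a_{ij}=0$ for $i\in I$ and $j\notin I$. So the $I\times I$ blocks define a quotient system, and their determinants have modulus at least $M^{-d}$.

Define new weights on $I$ by
$$\omega'_d=1,\qquad\frac{\omega'_{i+1}}{\omega'_i}=\max\Big(1,\frac{\omega_{i+1}}{Q\omega_i}\Big).$$
Then $\omega_i\le\omega_i'\le\min(1,Q^d\omega_i)$. Put $\tilde A_e=(\omega_i'a_{ij}/\omega_j')_{i,j\in I}$.

All entries of $\tilde A_e$ have modulus at most $M$. For $i\le j$ this holds because $\omega_i'\le\omega_j'$. For $i>j$, the ratio $\omega'_i/\omega'_j$ either equals $1$ or is at most $\omega_i/(Q\omega_j)$, and (11) applies in both cases. With the determinant bound, this shows that $\tilde A\in\mathcal C(|I|,M')$ for some $M'\ge M$ depending only on $d$ and $M$. As $\tilde A$ is conjugate to a quotient of $A$, we have $\lambda(\tilde A)\le\lambda$.

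Let $\Pi_ux=(\omega_i'x_i)_{i\in I}$ and $|x|_u=|\Pi_ux|$. Then $\Pi_{e^+}A_e=\tilde A_e\Pi_{e^-}$, and (7) holds with $w_u=b_d(u)$. Since $Q^{dt}$ is a constant, $|x|_u^t\asymp h(u,x)$. So (9) gives
$$\mathbb E_u|\tilde G_ny|^t\ge c\,e^{tn\lambda}|y|^t\qquad\text{for all }n,u,y.\tag{12}$$

**Step 4: negative moments.** Let $N=\lceil t^{-2}\rceil$ and $\Xi=\exp\big(t(\tilde\sigma_N(y)-N\lambda)\big)$. By (12), $\mathbb E_u\Xi\ge c$. By Lemma 7 applied to $\tilde A$, and since $\lambda(\tilde A)\le\lambda$,
$$\mathbb E_u\Xi^2\le\mathbb E_ue^{2t\tilde U_N(\lambda)}\le C.$$
The Paley–Zygmund inequality gives a constant $\alpha>0$ such that $\mathbb P_u(\tilde\sigma_N(y)\ge N\lambda-C/t)\ge2\alpha$. After enlarging $C$, Markov's inequality gives $\mathbb P_u(\tilde U_N(\lambda)>C/t)\le\alpha$.

Hence Lemma 3(ii) applies to $\tilde A$ with $a=\lambda$ and $R=C/t$. For a constant $s_0>0$ it gives
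$$\mathbb E_u\exp\Big(s_0t\max_{n\le N}|\tilde\sigma_n(y)-n\lambda|\Big)\le C\qquad\text{for all }u,y.$$
Put $s=s_0t$ and iterate over blocks of length $N$:
$$\mathbb E_ue^{-s(\tilde\sigma_n(y)-n\lambda)}\le C^{1+n/N}\le Ce^{Cs^2n}.$$
With $y=\Pi_ux$, this is (8). ∎

**Proof of Theorem B.** By (7), $|w_u|_u=1$ and $\|G_n\|\ge|G_nw_u|_{\xi_n}$. So (8) gives $\mathbb E_ue^{s(n\lambda-Y_n)}\le Ce^{Cs^2n}$ for $s\le s_0$. For $s>s_0$ the same bound follows from $|Y_n-n\lambda|\le2n\log M$.

By (2), Lemma 7 and the Cauchy–Schwarz inequality, $\mathbb E_ue^{sX_n(\lambda)}\le Ce^{Cs^2n}$ for all $s\ge0$. Apply Markov's inequality and optimize in $s$. ∎

## 6. Kantorovich contraction and the proof of Theorem A

Let $d\ge2$ and suppose that $\lambda_1-\lambda_2\ge\gamma>0$. Note that $\gamma\le2\log M$. Put
$$s=c_2\gamma,\qquad N=\lceil C_2\gamma^{-2}\rceil,$$
with $c_2$ small and then $C_2\ge1$ large, as fixed in the next proof. In particular we require $3s\le\min(s_0,1)$.

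Take the seminorms of Proposition 8 for the exponent $3s$. Define a Lyapunov function and a weighted cost on projective space by
$$V(u,x)=\Big(\frac{|x|}{|x|_u}\Big)^s\ge1,\qquad\kappa_u(x,y)=\Big(\frac{|x\wedge y|}{|x||y|}\Big)^sV(u,x)V(u,y).$$
We work on the invariant set $\{V<\infty\}$. Let $dx$ be the uniform probability on the unit sphere of $\mathbb C^d$. Since $\int|x_1|^{-1}dx<\infty$ on the complex sphere, (7) gives $\int V(u,x)\,dx\le C$.

**Proposition 9 (uniform Kantorovich contraction).** For all $u,x,y$,
$$\mathbb E_u\,\kappa_{\xi_N}(G_Nx,G_Ny)\le\tfrac12\,\kappa_u(x,y),\tag{13}$$
$$\mathbb E_u\big[e^{sZ_N(x)}V(\xi_N,G_Nx)\big]\le CV(u,x).\tag{14}$$

*Proof.* We have $\kappa_u(x,y)=|x\wedge y|^s\,|x|_u^{-s}\,|y|_u^{-s}$. Apply Hölder's inequality to these three factors, with exponents $(3,3,3)$. Bound the first by Lemma 7 for $\wedge^2A$, and the other two by (8). The left side of (13) is then at most
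$$Ce^{sN(\lambda_1+\lambda_2)-2sN\lambda_1+Cs^2N}\kappa_u(x,y)\le Ce^{-sN(\gamma-Cs)}\kappa_u(x,y).$$
Choose $c_2$ so that $Cs\le\gamma/2$. Then choose $C_2$ so that the prefactor is at most $1/2$.

The integrand in (14) equals $\|G_N\|^s|x|^s|G_nx|_{\xi_N}^{-s}$. So (14) follows from Hölder's inequality, Lemma 7 and (8), because $s^2N\le C$. ∎

Put $\Phi(G)=\int\log|Gx|\,dx$ and $L_n=\mathbb E_\pi\Phi(G_n)$. For a top right singular vector $w$ of $G$, we have $|Gx|\ge\|G\|\,|\langle w,x\rangle|$. It follows that
$$\big|\Phi(G)-\log\|G\|\big|\le C,\qquad|\Phi(G)-\Phi(G')|\le C\,\frac{\|G-G'\|}{\min(\|G\|,\|G'\|)}.\tag{15}$$

**Corollary 10.** For all $k\ge0$, we have $|L_{(k+1)N}-L_{kN}-N\lambda|\le C\gamma^{-1}2^{-k}$.

*Proof.* Let $f(u,x)=\mathbb E_u\sigma_N(x)$. Given two directions, choose unit representatives with $|x-y|\le\sqrt2\,|x\wedge y|$. Since $\log(1+z)\le z^s/s$,
$$\sigma_N(y)-\sigma_N(x)\le\log\big(1+|x-y|e^{Z_N(x)}\big)\le s^{-1}|x-y|^se^{sZ_N(x)}.$$
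By (14) and symmetry,
$$|f(u,x)-f(u,y)|\le C\gamma^{-1}\kappa_u(x,y).$$

Let $\nu_k$ be the law of $(\xi_{kN},[G_{kN}x])$, where $\xi_0\sim\pi$ and $x$ is uniform and independent of the path. Then $\nu_k(f)=L_{(k+1)N}-L_{kN}$.

Both $\nu_0$ and $\nu_1$ have marginal $\pi$ on $S$. Couple them with a common state and conditionally independent directions. The expected cost is at most $C\nu_1(V)$, which is bounded by (14). Now drive both points by the same edges. By (13),
$$|\nu_{k+1}(f)-\nu_k(f)|\le C\gamma^{-1}2^{-k}.$$
So $\nu_k(f)$ converges at this rate. Its limit is $N\lambda$, because $L_n/n\to\lambda$ by (15). ∎

**Proof of Theorem A.** The system $\wedge^jA$ has top exponent $\Lambda_j$ and top gap $\lambda_j-\lambda_{j+1}$, and $\wedge^j$ is Lipschitz on bounded sets. So it suffices to treat $j=1$. Put $r=\log(1/\delta)$. We may assume that $r$ is large, since the exponents are bounded.

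The stationary laws of $A$ and $B$ differ by at most $C\delta$. Indeed, by the Markov chain tree theorem they are rational functions of the weights, with denominators bounded below. So the two stationary edge paths can be coupled to agree up to time $n$, except with probability $Cn\delta$.

*The bound without a gap.* Take $n=\lfloor cr^2\rfloor$ with $c$ small. By Proposition 6, with positive probability the paths agree, $X_n^A(\lambda(A))\le r/4$ and $X_n^B(\lambda(B))\le r/4$. On this event, Lemma 2 gives $n|\lambda(A)-\lambda(B)|\le r/2+1$. Hence
$$|\lambda(A)-\lambda(B)|\le C/r.\tag{16}$$
The same argument applies to $\wedge^2$, so the top gaps of $A$ and $B$ differ by at most $C/r$.

*The bound with a gap.* Put $\gamma=(\lambda_1(A)-\lambda_2(A))/2$. If $\gamma r$ is below a large constant, (16) proves the theorem. Otherwise both systems have gap at least $\gamma$, and Corollary 10 applies to both with the same $N$.

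Let $k=\lfloor\gamma r\rfloor$ and $n\in\{kN,(k+1)N\}$. Then $n\le Cr/\gamma\le Cr^2\le r^3$. Let $\mathcal G$ be the event that the paths agree up to time $n$ and $X^A_n(\lambda(A))\le r/4$. By Theorem B,
$$\mathbb P(\mathcal G^c)\le Cn\delta+Ce^{-cr^2/n}\le Ce^{-c\gamma r}.$$
On $\mathcal G$, Lemma 2 and (15) give $|\Phi(G_n^A)-\Phi(G_n^B)|\le Ce^{-r/8}$. By Proposition 6, (15) and (16), this difference has $L^2$ norm at most $C\sqrt n+Cn/r\le C\sqrt n$. Therefore
$$|L_n^A-L_n^B|\le Ce^{-r/8}+C\sqrt n\,e^{-c\gamma r}\le C\gamma^{-1}e^{-c'\gamma r},$$
where we used $\sqrt n\le C\gamma^{-1}\sqrt{\gamma r}$.

Combine this with Corollary 10 and divide by $N\ge\gamma^{-2}$:
$$|\lambda(A)-\lambda(B)|\le C\gamma e^{-c\gamma r}\le\frac Cr\,e^{-c\gamma r/2}.$$
This is the claimed bound. ∎

## 7. Proof of Theorem C

Here constants depend on $\mu$. We use the following result.

**Theorem (Barrientos [B, Theorem A]).** If $\mu$ is compactly supported on $GL_d(\mathbb R)$ and $\lambda_1(\mu)>\lambda_2(\mu)$, there are $C,\theta,\delta_0>0$ such that $|\lambda_1(\nu)-\lambda_1(\mu)|\le C\Delta(\mu,\nu)^\theta$ for all compactly supported $\nu$ with $\Delta(\mu,\nu)<\delta_0$.

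*Upper bound.* For small $\delta$, the supports of all the laws $\nu$ lie in one compact set. Put $r=\frac12\log(1/\delta)$. By Markov's inequality, $\mu$ and $\nu$ can be coupled so that the two matrices differ by at most $e^{-r}$, except with probability $e^{-r}$.

Let $a=\lambda_1(\mu)$ and $N=\lfloor cr^2\rfloor$ with $c$ small. Proposition 6 for the fixed system $\mu$ and Lemma 2 give
$$\mathbb P\big(U_N^\nu(a)\le r/4+1\big)\ge1/2.$$
By Lemma 3(i), $\lambda_1(\nu)\le\lambda_1(\mu)+C/r$. Applying this to exterior powers gives
$$\Lambda_j(\nu)\le\Lambda_j(\mu)+C/r\qquad\text{for all }j.$$

*Lower bound.* Let $\lambda_{i+1}(\mu)=\dots=\lambda_k(\mu)$ be a maximal block of equal exponents, and set $\Lambda_0=0$. For $l\in\{i,k\}$ we have $|\Lambda_l(\nu)-\Lambda_l(\mu)|\le C\delta^\theta$. This is immediate if $l\in\{0,d\}$, and otherwise it is Barrientos's theorem for $\wedge^l\mu$.

On $[i,k]$, the sequence $\Lambda_j(\mu)$ is affine in $j$ and the sequence $\Lambda_j(\nu)$ is concave. Hence $\Lambda_j(\nu)\ge\Lambda_j(\mu)-C\delta^\theta$ for $i\le j\le k$. Since $\lambda_j=\Lambda_j-\Lambda_{j-1}$, the theorem follows. ∎

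## 8. Sharpness

The extremal examples are the random-field Ising matrices of Derrida and Hilhorst [DH]; see [GGG, GG] for precise asymptotics. We give the short lower bound that we need.

Let $0\le\gamma\le1/20$ and $\delta=e^{-r}$ with $r\ge100$. Take, each with probability $1/2$, the two matrices
$$\begin{pmatrix}1&\delta\\ \delta&e^{\pm1-\gamma}\end{pmatrix}.$$
If $\delta$ is replaced by $0$, the exponents are $0$ and $-\gamma$.

For $\delta>0$ the matrices are positive, so the upper left entry of a product is supermultiplicative. Moreover,
$$(G_{n+2})_{11}\ge\max\big(1,\ \delta^2e^{W_n-\gamma n}\big),$$
where $W_n$ is a simple random walk. Thus
$$\lambda_1\ge\frac{\mathbb E(W_n-\gamma n-2r)_+}{n+2}.$$
Take $n=\lfloor r^2/(1+\gamma r)\rfloor$, so that $\gamma n\le r$ and $8r\le n\le r^2$. The standard lower bound for binomial tails gives $\mathbb P(W_n\ge4r)\ge ce^{-Cr^2/n}$. Hence, with absolute constants,
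$$\lambda_1\ge c\,\frac{\delta^{C\gamma}}{\log(1/\delta)}.$$
So Theorem A is optimal up to its constants. The case $\gamma=0$ shows that Theorem C is optimal as well.
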